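# Nuclear C\*-algebras without nuclear shape systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $C([0,1]^2)$ is not an inductive limit of nuclear semiprojective C\*-algebras. It is not even an inductive limit of exact C\*-algebras with weakly semiprojective connecting maps. This answers both nuclear forms of Blackadar's shape problem in the negative. Every unital stably finite classifiable C\*-algebra with torsion in $K_0$ is a simple counterexample to the first form. The main step is that the canonical unitary of $C(\mathbb T)$ has no lift to the universal algebra of a contraction that generates an exact C\*-algebra. In the positive direction, we show that $C(S^2)$ is an inductive limit of semiprojective C\*-algebras.

## 1. Introduction

A homotopy theory needs small objects from which the others are assembled. For C\*-algebras, Østvær [Ø] obtained them by passing to presheaves. Within C\*-algebras this role is played by Blackadar's semiprojective algebras and maps [Bl]. They underlie Dadarlat's description of asymptotic morphisms [Da] and the theorem of Bunke and Duenzinger that $E$-theory is compactly assembled [BD].

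A \*-homomorphism $\alpha:D\to A$ is *semiprojective* if, for every increasing sequence of ideals $J_k\subset B$ and every $\varphi:A\to B/\overline{\bigcup J_k}$, the map $\varphi\alpha$ lifts to some $B/J_k$. It is *weakly semiprojective* if $\varphi\alpha$ is always a point-norm limit of maps that lift in this way. An algebra has either property if its identity map does, and then so does every map out of it. A *shape system* presents an algebra as a sequential inductive limit with semiprojective connecting maps.

Blackadar proved that every separable C\*-algebra has a shape system, but the algebras he used are far from nuclear. The following problem goes back to his 1985 paper [Bl, 4.4]. It is Problem LXXXVIII of Schafhauser, Tikuisis and White [STW].

> (1) Is every separable C\*-algebra an inductive limit of a sequence of semiprojective C\*-algebras?
>
> (2) Is every separable nuclear C\*-algebra an inductive limit of a sequence of semiprojective nuclear C\*-algebras? Or at least, of a sequence of nuclear C\*-algebras, with semiprojective connecting maps?

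A quasidiagonal version of (2) appears as an open question in Bunke's recent paper [Bu].

### Previous results

Question (2) has a positive answer for limits of one-dimensional noncommutative CW (NCCW) complexes, by Eilers, Loring and Pedersen [ELP]. It also has one for UCT Kirchberg algebras, by Enders [En1], following Szymański and Spielberg.

For (1), Loring and Shulman [LS] showed that cones are limits of projective algebras and that $C([0,1]^2)$ is a limit of semiprojective algebras. Thiel [Th2] showed that the class of such limits is closed under shape domination.

On the negative side, Sørensen and Thiel [ST] proved that commutative semiprojective algebras have dimension at most one. Enders [En2] extended this to subhomogeneous algebras. These results rest on the Toeplitz extension, which is nuclear, so they do not exclude nuclear building blocks.

### New results

Let $\operatorname{Prim}_L(A)$ be the space of kernels of $L$-dimensional irreducible representations of $A$.

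**Theorem A.** *Let $A$ be the inductive limit of a sequence of separable exact C\*-algebras with weakly semiprojective connecting maps. Then $\dim\operatorname{Prim}_L(A)\le1$ for every $L\ge1$. In particular, this holds if $A$ is itself separable, exact and weakly semiprojective.*

So **both questions in (2) have a negative answer**, as does the quasidiagonal version. The algebra $C([0,1]^2)$ is a counterexample to all three.

A compact metrizable space of dimension at most one is an inverse limit of finite graphs. Hence $C(X)$ has a nuclear shape system if and only if $\dim X\le 1$. Since the space $\operatorname{Hom}(A,\mathbb C)$ is a homotopy invariant of $A$, no C\*-algebra homotopy equivalent to $C(S^2)$ has one.

Theorem A comes from a lifting theorem. Let $\mathcal U$ be the universal unital C\*-algebra generated by a contraction $z$. Let $q:\mathcal U\to C(\mathbb T)$ send $z$ to the identity function.

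**Theorem B.** *Let $a\in M_L(\mathcal U)$. Suppose that $q(a)$ is invertible and that $\det q(a)$ has nonzero winding number. Then $C^*(1,a)$ is not exact.*

An algebra is *locally subhomogeneous* if each finite subset lies arbitrarily close to a subhomogeneous subalgebra.

**Theorem C.** *For a separable unital locally subhomogeneous C\*-algebra $A$, the following are equivalent.*

1. *$A$ is an inductive limit of separable exact weakly semiprojective C\*-algebras.*
2. *$A$ is an inductive limit of separable nuclear semiprojective C\*-algebras.*
3. *$A$ is an inductive limit of one-dimensional NCCW complexes.*

*These conditions force $K_0(A)$ to be torsion-free. They therefore fail for every unital, simple, separable, nuclear, stably finite, $\mathcal Z$-stable UCT algebra with torsion in $K_0$.*

Question (1) is not settled here. We do settle the case of the two-sphere, which to our knowledge was open.

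**Theorem D.** *$C(S^2)$ is an inductive limit of semiprojective C\*-algebras, with surjective connecting maps.*

### Method

We evaluate $a$ on matrix contractions whose defect has rank at most $r$ and whose size is of order $Nr$. From each evaluation we extract a truncated characteristic function, in the sense of Sz.-Nagy and Foias. An Euler class shows that it takes $\exp(cNr^2)$ small sets to cover the resulting matrices. Exactness would give a cover by $\exp(Cr^2\log N)$ such sets, for large $r$. These bounds conflict when $N$ is large.

Euler classes as C\*-algebraic obstructions go back to Villadsen [Vi]. Counting unitary orbits of matrix approximations goes back to Voiculescu [Vo] and Jung [Ju]. Our use of quasicentral approximate units follows [LS].

Throughout, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the *unnormalized* Hilbert–Schmidt and trace norms. Hermitian vector bundles are identified with their Hilbert modules of sections, and $\underline{\mathbb C}^r$ is the trivial bundle of rank $r$.

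## 2. Two lemmas

The first lemma is the only place where exactness enters the proof of Theorem B.

**Lemma 2.1.** *Let $D$ be separable, unital and exact. Let $F\subset D$ be finite and $\theta>0$. There is an integer $\nu$ with the following property. For every $\ell$, the unital representations $D\to M_\ell$ can be divided into at most $\nu$ classes such that, for $\pi,\pi'$ in the same class, some unitary $W$ satisfies*
$$\|\pi(x)-W\pi'(x)W^*\|_2\le\theta\sqrt\ell\qquad(x\in F).$$

*Proof.* The tracial state space of $D$ is compact and metrizable. It therefore suffices to find $\delta>0$, independent of $\ell$, such that $W$ exists whenever the normalized traces of $\pi$ and $\pi'$ are $\delta$-close.

Suppose there is no such $\delta$. Then there are pairs $\pi_i,\pi_i':D\to M_{\ell_i}$ admitting no $W$, whose normalized traces converge to a common trace $\tau$. This trace is amenable. Exact algebras are locally reflexive [BO, §9.4], and an amenable trace on a locally reflexive algebra generates a hyperfinite von Neumann algebra [Br, Theorems 3.2.2 and 4.3.3].

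The two sequences thus define trace-preserving embeddings of the hyperfinite algebra $\pi_\tau(D)''$ into a tracial ultraproduct of the $M_{\ell_i}$, which is a finite factor. The embeddings are unitarily conjugate on each finite-dimensional subalgebra, so they are approximately unitarily equivalent. Lifting a suitable unitary from the ultraproduct gives a contradiction. ∎

The second lemma is a failure of cancellation for Hilbert modules. Its construction is modelled on Blaschke–Potapov products.

**Lemma 2.2.** *For all $r,n\ge1$ there exist*

- *a closed manifold $\mathcal M$;*
- *a rank $r$ bundle $K$ over $\mathcal M$ whose top Chern class satisfies $c_r(K)^n\ne0$;*
- *a countably generated Hilbert $C(\mathcal M)$-module $\mathcal H$, all of whose fibres have dimension at most $n$;*
- *a unitary $\mathcal H\oplus\underline{\mathbb C}^r\to\mathcal H\oplus K$.*

*Proof.* Regard $C(S^2)$ as the functions on the closed disc $\overline{\mathbb D}$ that are constant on the boundary. Let $H$ be the module of functions whose boundary values are a constant multiple of $\bar\zeta$. This is a line bundle whose Chern class generates $H^2(S^2)$. The matrix
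$$\begin{pmatrix}\zeta&\sqrt{1-|\zeta|^2}\\-\sqrt{1-|\zeta|^2}&\bar\zeta\end{pmatrix}$$
defines a unitary of Hilbert $C(S^2)$-modules
$$C_0(\mathbb D)\oplus C(S^2)\cong C_0(\mathbb D)\oplus H.\tag{2.1}$$

Start with $\mathcal M_0$ a point, $K_0=\mathbb C^r$ and $\mathcal H_0=0$. Put $\mathcal M_i=S^2\times\mathbb P(K_{i-1})$. Let $\Lambda_i\subset K_{i-1}$ be the tautological line bundle. Let $H_i$ and $I_i$ be the pullbacks of $H$ and $C_0(\mathbb D)$ from the new sphere. Suppressing other pullbacks, define
$$K_i=\Lambda_i^\perp\oplus(\Lambda_i\otimes H_i),\qquad \mathcal H_i=\mathcal H_{i-1}\oplus(\Lambda_i\otimes I_i).$$
Tensoring (2.1) with $\Lambda_i$ shows inductively that $\mathcal H_i\oplus\underline{\mathbb C}^r\cong\mathcal H_i\oplus K_i$. The fibres of $\mathcal H_i$ have dimension at most $i$. Take $(\mathcal M,K,\mathcal H)=(\mathcal M_n,K_n,\mathcal H_n)$.

Write $x_i=c_1(\Lambda_i)$ and $h_i=c_1(H_i)$, so that $h_i^2=0$. The total Chern class is
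$$c(K)=\prod_{i=1}^n\frac{1+x_i+h_i}{1+x_i}=\prod_{i=1}^n\bigl(1+h_i(1+x_i)^{-1}\bigr).$$
Let $\mathfrak h$ be the ideal generated by the $h_i$. Then $\mathfrak h^{n+1}=0$, and $c_r(K)\equiv\sum_i h_i(-x_i)^{r-1}$ modulo $\mathfrak h^2$. Hence
$$c_r(K)^n=n!\prod_{i=1}^n h_i(-x_i)^{r-1}.$$
The $i$-th factor generates the top cohomology of the fibre $S^2\times\mathbb{CP}^{r-1}$ of $\mathcal M_i\to\mathcal M_{i-1}$. Successive integration along the fibres gives $\int_{\mathcal M}c_r(K)^n=\pm n!$. ∎

## 3. Proof of Theorem B

Suppose that $D=C^*(1,a)$ is exact. Replacing $a$ by $a^*$ if necessary, assume that the winding number $w$ is positive.

The ideal $J=\ker q$ is generated by $1-zz^*$ and $1-z^*z$. Let $J_0$ be the ideal generated by $1-zz^*$ alone. Then $\mathcal U/J_0$ is the Toeplitz algebra, with $z$ acting as the backward shift. A bar will denote images in matrices over this quotient.

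We use the following consequence of [KR, Lemma 2.2].

$(*)$ If $x\ge0$ lies in the closed ideal generated by $y\ge0$, and $\delta>0$, then $(x-\delta)_+$ is a finite sum $\sum_i v_iyv_i^*$.

### Step 1. Modifying $a$

Choose $0<\mu\le1$ with $q(a)^*q(a)\ge2\mu$, and put
$$e=(\mu-a^*a)_+,\qquad e'=(\mu-aa^*)_+.$$
These elements belong to $D$. Since $(2\mu-a^*a)_+$ and $(2\mu-aa^*)_+$ lie in $M_L(J)$, fact $(*)$ gives an integer $p\ge w$ with the following property:

$$\operatorname{rank}e,\ \operatorname{rank}e'\le pr\quad\text{in any representation where }1-zz^*\text{ and }1-z^*z\text{ have rank}\le r.\tag{3.1}$$

The operator $\bar a$ is Fredholm of index $w>0$. Choose a partial isometry from a subspace of $\ker\bar a$ onto $\ker\bar a^*$. It has finite rank, so it lifts to a contraction $f\in M_L(\mathcal U)$. Put
$$b_0=a+e'fe.$$
Then $\bar b_0=\bar a+\mu^2\bar f$ is surjective. Choose $\lambda>0$ with $\bar b_0\bar b_0^*\ge2\lambda$, and define by functional calculus
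$$b=\max(b_0b_0^*,\lambda)^{-1/2}\,b_0.$$
This is a contraction, and $q(b)$ is the unitary part of $q(a)$.

We have $1-bb^*=(1-b_0b_0^*/\lambda)_+$, while $(2-b_0b_0^*/\lambda)_+\in M_L(J_0)$. By $(*)$, after increasing $p$, there is $v\in M_{L\times p}(\mathcal U)$ with
$$1-bb^*=v\bigl((1-zz^*)\otimes1_p\bigr)v^*.\tag{3.2}$$

All these choices are now fixed. Let $N\ge p$ and $r\ge1$ be integers, and set
$$n=wNr,\qquad m=Nr,\qquad k=2LwN,\qquad s=(k+1)pr.$$
Below, $C$ denotes constants independent of $N$, $r$ and the tolerance $\theta$ of Step 5. Note that
$$\kappa\le m/s\le1,\qquad\text{where }\kappa=1/(3Lwp).\tag{3.3}$$

### Step 2. A set of matrices

Take $\mathcal M,K,\mathcal H$ from Lemma 2.2. Let $(Z\ \ Z'):\mathcal H\oplus\underline{\mathbb C}^r\to\mathcal H$ be the first row of the unitary. It is a coisometry whose kernel is isomorphic to $K$.

The operators $1-ZZ^*=Z'Z'^*$ and $1-Z^*Z$ factor through bundles of rank $r$. So the representation $\rho$ of $\mathcal U$ defined by $z\mapsto Z$ sends $J$ into the compact operators on $\mathcal H$. Put
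$$B=\rho(b),\qquad R=\rho(v)(Z'\otimes1_p):\underline{\mathbb C}^{pr}\to\mathcal H^L.$$
By (3.2), $BB^*+RR^*=1$. The projection
$$P=1-(B\ \ R)^*(B\ \ R)$$
is compact, because $1-B^*B$ and $R$ are compact. Its range is therefore a vector bundle $K'\subset\mathcal H^L\oplus\underline{\mathbb C}^{pr}$. Counting dimensions in each fibre shows that $K'$ has rank $pr$.

We use the $K^0(\mathcal M)$-valued index of Fredholm operators between Hilbert modules [Ex]. It is additive and invariant under homotopy and compact perturbation. For a coisometry it is the class of the kernel. Thus
$$[K]=\operatorname{Ind}Z+r,\qquad [K']=\operatorname{Ind}B+pr.$$
Since $q(b)$ is homotopic through invertibles to $\operatorname{diag}(q(z)^w,1,\dots,1)$, we have $\operatorname{Ind}B=w\operatorname{Ind}Z$. Therefore
$$[K']=w[K]+(p-w)r.\tag{3.4}$$

Define a bundle map $\Theta:\underline{\mathbb C}^s=(\underline{\mathbb C}^{pr})^{k+1}\to K'$ by
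$$\Theta(\xi_0,\dots,\xi_k)=P\Bigl(\sum_{j=1}^kB^{j-1}R\xi_j,\ \xi_0\Bigr).$$
A subscript $y$ denotes the fibre at $y\in\mathcal M$. Let
$$\Omega=\{Y^*\Theta_y:\ y\in\mathcal M,\ Y:\mathbb C^r\to K'_y\text{ an isometry}\}\subset M_{r\times s}(\mathbb C).$$
We claim that
$$\|X\|\le1\quad\text{and}\quad\|X\|_2^2\ge r/2\qquad(X\in\Omega).\tag{3.5}$$

The sum $\sum_{j<k}B^jRR^*B^{*j}$ telescopes to $1-B^kB^{*k}$. Hence
$$\Theta\Theta^*=P-P(B^kB^{*k}\oplus0)P\le P.$$
Put $\Delta_y=(1-B_y^*B_y)^{1/2}$ and $d_j=\|\Delta_yB_y^j\|_2^2$. The upper left corner of $P_y$ is $\Delta_y^2$, so $\operatorname{Tr}(P_y-\Theta_y\Theta_y^*)=d_k$.

The sequence $d_j=\|B_y^j\|_2^2-\|B_y^{j+1}\|_2^2$ is nonincreasing and has sum at most $Ln$. Thus $d_k\le Ln/(k+1)\le r/2$, and (3.5) follows.

### Step 3. Every $V\in M_{s\times m}(\mathbb C)$ satisfies $XV=0$ for some $X\in\Omega$

This is a Thom–Porteous argument. Put $t=(p-w)r<m$. Let $G$ be the Grassmannian of $(m-t)$-planes in $\mathbb C^m$, with tautological bundle $\mathcal S$. Restricting $\Theta V$ to $\mathcal S$ gives a section of $\mathcal S^*\otimes K'$ over $\mathcal M\times G$. By (3.4),
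$$c_{\rm top}(\mathcal S^*\otimes K')=c_{\rm top}(\mathcal S^*)^t\,c_{\rm top}(\mathcal S^*\otimes K)^w.$$
The first factor is the class of a point of $G$, since $t$ independent linear forms vanish together on exactly one $(m-t)$-plane, transversally. The product therefore equals
$$c_r(K)^{w(m-t)}\times[\mathrm{pt}].$$
This is nonzero because $w(m-t)\le n$.

So the section has a zero. At some $y$, the map $\Theta_yV$ consequently has rank at most $t\le pr-r$. Choose $Y$ with range orthogonal to the range of $\Theta_yV$. Then $X=Y^*\Theta_y$ satisfies $XV=0$.

### Step 4. The lower bound

Put $\eta=\sqrt\kappa/12$. Let $\mathcal N$ be the least number of sets of $\|\cdot\|_2$-diameter at most $\eta\sqrt r$ that cover $\Omega$. We show that
$$\mathcal N\ge\tfrac12\exp(Nr^2/11).\tag{3.6}$$

Let $V\in M_{s\times m}(\mathbb C)$ have independent standard complex Gaussian entries. Fix $X\in\Omega$, and let $\lambda_1,\dots,\lambda_r\in[0,1]$ be the eigenvalues of $XX^*$. Using $1+\lambda_i\ge2^{\lambda_i}$ and (3.5), we get
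$$\mathbb E\exp(-\|XV\|_2^2)=\prod_i(1+\lambda_i)^{-m}\le2^{-mr/2}.$$
Markov's inequality gives
$$\mathbb P\bigl(\|XV\|_2^2\le mr/4\bigr)\le\exp(mr/4)\,2^{-mr/2}\le\exp(-mr/11).\tag{3.7}$$

A real standard Gaussian $s\times m$ matrix has expected norm at most $\sqrt s+\sqrt m$ [DS, Theorem II.13]. Hence $\mathbb E\|V\|\le3\sqrt s$, and $\|V\|\le6\sqrt s$ with probability at least $1/2$.

Choose a point of $\Omega$ in each set of a minimal cover. Suppose that $\|V\|\le6\sqrt s$. Step 3 gives $X\in\Omega$ with $XV=0$, and some chosen point $X'$ is within $\eta\sqrt r$ of $X$. By (3.3),
$$\|X'V\|_2^2\le36s\eta^2r\le mr/4.$$
Summing (3.7) over the chosen points gives $1/2\le\mathcal N\exp(-mr/11)$, which is (3.6).

### Step 5. The upper bound

Let $\pi_y$ be the representation of $M_L(\mathcal U)$ given by $z\mapsto Z_y\oplus1$, where the identity summand is chosen to make $\pi_y$ have dimension exactly $Ln$. Then $\pi_y(b)$ is the direct sum of $B_y$ and a unitary. From now on write $B_y$ for $\pi_y(b)$, and set
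$$\Delta_y=(1-B_y^*B_y)^{1/2},\qquad\Delta_y'=(1-B_yB_y^*)^{1/2}.$$
Both have rank at most $pr$.

Let $X=Y^*\Theta_y$. Write $Y=(Y_1,Y_2)$ according to the inclusion $K'_y\subset\mathcal H_y^L\oplus\mathbb C^{pr}$. Since $P_yY=Y$,
$$X=\bigl(Y_2^*,\ Y_1^*R_y,\ Y_1^*B_yR_y,\ \dots,\ Y_1^*B_y^{k-1}R_y\bigr).$$
We have $Y_1Y_1^*\le\Delta_y^2$ and $R_yR_y^*=(\Delta_y')^2$. So $Y_1=\Delta_yY'$ and $R_y=\Delta'_yR'$ for contractions $Y'$ and $R'$, and
$$X=\Bigl(Y_2^*,\ \bigl(Y'^*\Delta_yB_y^j\Delta_y'R'\bigr)_{0\le j<k}\Bigr).\tag{3.8}$$
We may conjugate $\pi_y$ by any unitary, since the unitary can be absorbed into $Y'$ and $R'$.

Fix $0<\theta<1$. The unit ball of a real normed space of dimension $d$ is covered by at most $(3/\theta)^d$ balls of radius $\theta$. We subdivide the pairs $(y,Y)$ in three stages.

**(a) The representation of $D$.** Apply Lemma 2.1 to $\{a,e,e'\}$ with tolerance $\theta/\sqrt{LwN}$. It divides $\mathcal M$ into at most $\nu$ classes, where **$\nu$ does not depend on $r$**. Fix a member $\pi$ of a class. After conjugation, every $\pi_y$ in that class satisfies
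$$\|\pi_y(x)-\pi(x)\|_2\le\theta\sqrt r\qquad(x=a,e,e').$$

**(b) The element $f$.** The matrix $\pi_y(b_0)$ is within $3\theta\sqrt r$ of
$$\pi(a)+\pi(e')\pi_y(f)\pi(e).$$
This expression depends only on the compression of $\pi_y(f)$ between the ranges of $\pi(e)$ and $\pi(e')$. By (3.1), that compression lies in the operator-norm unit ball of a space of real dimension at most $2p^2r^2$. The class therefore splits into at most $(3/\theta)^{2p^2r^2}$ subclasses, on each of which $\pi_y(b_0)$ varies by at most $C\theta\sqrt r$ in $\|\cdot\|_2$.

The map $x\mapsto\max(xx^*,\lambda)^{-1/2}x$ is Lipschitz for $\|\cdot\|_2$, uniformly in the matrix size. To see this, apply the scalar Lipschitz function $u\mapsto u/\max(|u|,\sqrt\lambda)$ to the Hermitian matrix $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$. Fixing a point $o$ of a subclass, we conclude that
$$\|B_y-B_o\|_2\le C\theta\sqrt r$$
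throughout that subclass.

**(c) The contractions in (3.8).** The Powers–Størmer inequality and the rank bounds give
$$\|\Delta_y-\Delta_o\|_2^2\le\|\Delta_y^2-\Delta_o^2\|_1\le\sqrt{2pr}\,\|\Delta_y^2-\Delta_o^2\|_2\le C\theta r.$$
The same estimate holds for $\Delta'$. So replacing $\Delta_y,B_y,\Delta'_y$ by $\Delta_o,B_o,\Delta'_o$ in (3.8) changes $X$ by at most $Ck^2\sqrt{\theta r}$.

The resulting matrix depends only on $Y_2$ and on the compressions of $Y'$ and $R'$ to the ranges of $\Delta_o$ and $\Delta'_o$. For the maximum of the three operator norms, this triple lies in a unit ball of real dimension at most $6p^2r^2$. Each block of (3.8) has $r$ rows. Moving the triple by $2\theta$ therefore moves the matrix by at most $Ck\theta\sqrt r$.

Altogether, $\Omega$ is covered by at most $\nu(3/\theta)^{8p^2r^2}$ sets of diameter at most $Ck^2\sqrt{\theta r}$. Since $k=2LwN$, this diameter is at most $\eta\sqrt r$ when $\theta=\theta_0N^{-4}$, for a constant $\theta_0>0$ independent of $N$ and $r$. Comparison with (3.6) gives
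$$\tfrac12\exp(Nr^2/11)\le\nu\,(3N^4/\theta_0)^{8p^2r^2}.$$
Take logarithms, divide by $r^2$, and let $r\to\infty$ with $N$ fixed. We obtain
$$N/11\le8p^2\log(3N^4/\theta_0)\qquad\text{for every }N\ge p.$$
This is false for large $N$, and Theorem B follows. ∎

## 4. Proof of Theorem A

Adjoin a new unit to every algebra of the system. This preserves exactness, and $\operatorname{Prim}_L(A)$ is a subspace of $\operatorname{Prim}_L$ of the unitization. We may thus assume that all algebras, homomorphisms and approximate lifts are unital.

Call a space a *prism* if it is the product of a compact polyhedron and a Hilbert cube. Every compact subset of the Hilbert cube is the intersection of a decreasing sequence of prisms.

**Proposition 4.1.** *Let $\alpha:D\to A'$ be weakly semiprojective, with $D$ separable and exact. Let $T$ be a prism, let $\varphi:A'\to C(T,M_L)$, and let $a\in D$. Put $g=\det\varphi\alpha(a)$. Then $g$ has winding number zero on every singular $1$-cycle in $\{g\ne0\}$ that bounds in $T$.*

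*Proof.* We may assume that $T$ is connected and that the cycle is a sum of loops $\gamma_1,\dots,\gamma_j$ in $\{g\ne0\}$, with $j\ge1$. Choose a base point $x_0$ with $g(x_0)\neq0$. Diagonal evaluation defines a map
$$T^{j+1}\to\mathcal R:=\operatorname{Hom}(C(T),M_{j+1}).$$

Consider the induced homomorphism $\pi_1(T)^{j+1}\to\pi_1(\mathcal R)$. Its restrictions to the different factors coincide. Indeed, permutation matrices are connected to the identity in $U(j+1)$, and conjugation fixes the base point of $\mathcal R$. The images of different factors also commute. So the homomorphism factors through the sum map $\pi_1(T)^{j+1}\to H_1(T)$.

It follows that the loop $(\gamma_1,\dots,\gamma_j,x_0)$ is null-homotopic in $\mathcal R$. Put $L'=L(j+1)$. Combining a null-homotopy with $\varphi$, we obtain
$$\varphi':A'\to M_{L'}(C(\overline{\mathbb D})).$$
The element $\varphi'\alpha(a)$ is invertible on the boundary circle, and its determinant there has the winding number in question.

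Let $\mathcal U_\delta$ be the universal unital algebra of a contraction $x$ with $\|[x^*,x]\|\le\delta$. As $\delta\downarrow0$, these algebras form a surjective system with limit $C(\overline{\mathbb D})$. By weak semiprojectivity, there are $\delta>0$ and a homomorphism $D\to M_{L'}(\mathcal U_\delta)$ that lifts $\varphi'\alpha$ as accurately as we like at $a$.

Now take $u$ far out in a quasicentral approximate unit of $J\subset\mathcal U$. Since $[z^*,z]\in J$, the contraction $(1-u)z$ has self-commutator of norm at most $\delta$. It defines a map $\mathcal U_\delta\to\mathcal U$ lifting the boundary restriction $\mathcal U_\delta\to C(\mathbb T)$.

Composing, we get $\psi:D\to M_{L'}(\mathcal U)$ such that $q\psi(a)$ is invertible, with the same winding number. Quotients and subalgebras of exact algebras are exact [BO]. By Theorem B, the winding number is zero. ∎

The next lemma passes from winding numbers to covering dimension. Varying $\lambda$ removes the torsion obstructions.

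**Lemma 4.2.** *Let $T$ be a prism and $g\in C(T)$. Suppose that, for every $\lambda\in\mathbb C$, the function $g-\lambda$ has winding number zero on every $1$-cycle in $\{g\neq\lambda\}$ that bounds in $T$. Then $g$ is a uniform limit of invertible functions.*

*Proof.* Put $Z_\lambda=g^{-1}(\lambda)$ and
$$G_\lambda=\operatorname{coker}\bigl(H_1(T\setminus Z_\lambda)\to H_1(T)\bigr)\subset H_1(T,T\setminus Z_\lambda).$$
Suppose that $H_1(T)$ is generated by $d$ elements. If $Z$ is the union of finitely many of the disjoint closed sets $Z_\lambda$, excision gives
$$H_1(T,T\setminus Z)=\bigoplus_\lambda H_1(T,T\setminus Z_\lambda).$$
Torsion elements of this group map to zero in the free group $H_0(T\setminus Z)$, so they come from $H_1(T)$. Its torsion subgroup is therefore generated by at most $d$ elements.

Hence, for each prime, at most $d$ of the groups $G_\lambda$ contain an element of that order. So $G_\lambda$ is free for all but countably many $\lambda$.

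Given $\delta>0$, choose such a $\lambda$ with $|\lambda|<\delta$. By hypothesis, the winding number of $g-\lambda$ descends to the image of $H_1(T\setminus Z_\lambda)$ in $H_1(T)$. This image is a direct summand, so the winding number extends to a homomorphism $H_1(T)\to\mathbb Z$. Let $u:T\to\mathbb T$ induce that homomorphism. On the locally path-connected space $T\setminus Z_\lambda$ we can write
$$g-\lambda=|g-\lambda|\,u\exp(i\phi)$$
with $\phi$ real and continuous.

Choose a continuous $\chi:T\to[0,1]$ that vanishes near $Z_\lambda$ and equals $1$ where $|g-\lambda|\ge\delta$. Then
$$\max(|g-\lambda|,\delta)\,u\exp(i\chi\phi)$$
is invertible and within $3\delta$ of $g$. ∎

*Proof of Theorem A.* Write $A=\varinjlim A_i$. By Fell's theorem, the $L$-homogeneous subquotient of $A$ is a locally trivial $M_L$-bundle over $\operatorname{Prim}_L(A)$. So $\operatorname{Prim}_L(A)$ is a countable union of compact metrizable sets $X$, each admitting a surjection $A\to C(X,M_L)$.

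By the countable sum theorem, it suffices to prove $\dim X\le1$. This is equivalent to density of the invertible elements in $C(X)$.

Let $h\in C(X)$. Choose $i$ such that the image of $A_i$ in $C(X,M_L)$ nearly contains $he_{11}$ and the constant matrix units $e_{jk}$. Write $X$ as a decreasing intersection of prisms. Since $A_{i+1}\to A_{i+2}$ is weakly semiprojective, the map $A_{i+1}\to C(X,M_L)$ lifts approximately to
$$\varphi:A_{i+1}\to C(T,M_L)$$
for some prism $T\supset X$. Let $E$ be the image of $A_i$ in $C(T,M_L)$.

After shrinking $T$, the algebra $E$ nearly contains the constant matrix units. It therefore contains a unital system of matrix units $e'_{jk}$ close to them. The projection $e'_{11}$ has rank one everywhere. Choose $x\in E$ close to $he_{11}$ on $X$. Then $e'_{11}xe'_{11}=ge'_{11}$ for some $g\in C(T)$, and $g|_X$ is close to $h$.

For each $\lambda$, the element $(g-\lambda)e'_{11}+1-e'_{11}$ of $E$ has determinant $g-\lambda$. Proposition 4.1, applied to $A_i\to A_{i+1}$, verifies the hypothesis of Lemma 4.2. So $g$ is a limit of invertible functions. All the approximations can be made arbitrarily accurate, so $h$ is also a limit of invertible functions. ∎

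## 5. Proof of Theorem C

One-dimensional NCCW complexes are nuclear and semiprojective [ELP]. Hence $(3)\Rightarrow(2)\Rightarrow(1)$.

Assume (1), and write $A=\varinjlim S_i$. Choose subhomogeneous subalgebras $C_k\subset A$ with $\operatorname{dist}(x,C_k)\to0$ for all $x\in A$. They give a homomorphism $A\to\prod C_k/\bigoplus C_k$. By weak semiprojectivity, each map $S_i\to A$ is a point-norm limit of homomorphisms into the algebras $C_k$.

The images of these homomorphisms are subhomogeneous quotients of $S_i$. By Theorem A, all their spaces $\operatorname{Prim}_L$ have dimension at most one. The same holds after adjoining $1_A$.

A separable unital subhomogeneous algebra with this property is locally approximated by one-dimensional NCCW complexes [ENST, Theorem B and Remark 2.2(iii)]. So $A$ is locally approximated by them as well. A separable algebra that is locally approximated by a class of semiprojective algebras is an inductive limit of members of that class [Th1, Theorem 3.9]. This proves (3).

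A one-dimensional NCCW complex is an extension of a finite-dimensional algebra $F_0$ by the suspension of a finite-dimensional algebra. Its $K_0$-group therefore embeds in $K_0(F_0)$. So (3) forces $K_0(A)$ to be torsion-free.

Finally, the classifiable algebras in the statement are inductive limits of subhomogeneous algebras, by the classification and range theorems. See [STW, Theorem 2] and [Li, Theorem 1.2]. The latter also provides examples with torsion in $K_0$. ∎

## 6. Proof of Theorem D

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. A self-adjoint $F\in B\otimes M_2$ has the form
$$F=m\otimes1+\sum_kx_k\otimes\sigma_k$$
with self-adjoint coefficients. Write $m=m(F)$. The equation $F^2=1$ is equivalent to
$$m^2+\sum_kx_k^2=1,\qquad[x_1,x_2]=i(mx_3+x_3m)\ \text{ and its cyclic permutations}.\tag{6.1}$$
We call such an $F$ a *symmetry*.

Let $S_\varepsilon$ be the universal unital C\*-algebra for (6.1) and $\|m\|\le\varepsilon$. Then $S_0=C(S^2)$, and $S_\varepsilon$ is the limit of the surjective system $S_{\varepsilon+\delta}$ as $\delta\downarrow0$. Theorem D therefore follows from the next result.

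**Proposition 6.1.** *If $0<\varepsilon<1$ and $1/\varepsilon$ is not an integer, then $S_\varepsilon$ is semiprojective.*

The excluded values come from the fuzzy spheres [Ma].

*Proof.* **An average of $m$ has smaller norm.** Define the unital completely positive map
$$\Phi(y)=mym+\sum_kx_kyx_k=m\bigl(F(y\otimes1)F\bigr),$$
and put $m_n=\frac1n\sum_{j=0}^{n-1}\Phi^j(m)$. We claim that $\|m_n\|<\varepsilon$ in $S_\varepsilon$ for some $n$.

Otherwise, choose states $\omega_n$ with $|\omega_n(m_n)|\ge\varepsilon$. A cluster point $\omega$ of the states $\frac1n\sum_{j<n}\omega_n\circ\Phi^j$ is $\Phi$-invariant and satisfies $\omega(m)=\pm\varepsilon$. Replacing $F$ by $-F$ if necessary, assume that $\omega(m)=\varepsilon$.

Then $\omega(\Phi^j(\varepsilon-m))=0$ for every $j$. By positivity, $\omega(v^*(\varepsilon-m)v)=0$ for every word $v$ in the generators. So $m=\varepsilon$ in the GNS representation of $\omega$.

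By (6.1), the bounded operators $x_k/(2\varepsilon)$ then satisfy the angular momentum relations, with Casimir operator $(\varepsilon^{-2}-1)/4$. They integrate to a unitary representation of $SU(2)$. On an irreducible subrepresentation of dimension $d$, the Casimir operator equals $(d^2-1)/4$. Thus $\varepsilon=1/d$, contrary to the hypothesis. This proves the claim.

Fix such an $n$. Since $S_\varepsilon=\varinjlim S_{\varepsilon+\delta}$, there are $\delta,\eta>0$ such that every symmetry with $\|m\|\le\varepsilon+\delta$ satisfies $\|m_n\|\le\varepsilon-\eta$.

**A deformation that decreases $\|m\|$.** Put
$$y=-\frac1n\sum_{j=0}^{n-1}\sum_{l=0}^{j-1}\Phi^l(m).$$
Then $\|y\|\le n$ and $y-\Phi(y)=m_n-m$. For small $t\geq 0$, define
$$T_t(F)=\operatorname{sign}(F+2t\,y\otimes1).$$
For self-adjoint $Y$ of bounded norm we have, uniformly,
$$\operatorname{sign}(F+2tY)=F+t(Y-FYF)+O(t^2).$$
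Hence $m(T_tF)=(1-t)m+tm_n+O(t^2)$. There is therefore $t_0>0$ such that, for $0\le s\le\delta$ and $0\le t\le t_0$,
$$\|m(F)\|\le\varepsilon+s\quad\Longrightarrow\quad\|m(T_tF)\|\le\varepsilon+s-t\eta/2.\tag{6.2}$$

**Deforming inside an ideal.** Put $s_0=\min(\delta,\eta t_0/2)$. Let $I$ be an ideal in a separable unital algebra $B$. Let $F\in B\otimes M_2$ be a symmetry with
$$\|m(F)\|\le\varepsilon+s,\qquad\|m(F)+I\|\le\varepsilon,\qquad0<s\le s_0.$$
Take a quasicentral approximate unit $(u_j)$ of $I$. Put $t=2s/\eta$ and
$$F_j=\operatorname{sign}\bigl(F+2t\,u_j^{1/2}yu_j^{1/2}\otimes1\bigr).$$
Then $F_j\equiv F$ modulo $I\otimes M_2$, and $\|F_j-F\|\le Cs$ for a constant $C$ depending only on $\varepsilon$.

In $\prod B/\bigoplus B$, the element $u=(u_j)$ commutes with $B$ and satisfies $(1-u)I=0$. An irreducible representation $\pi$ of $C^*(B,u)$ sends $u$ to a scalar $\lambda\in[0,1]$. It sends the class of $(F_j)$ to $T_{\lambda t}(\pi F)$.

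- If $\lambda=1$, then (6.2) gives $\|m(T_t(\pi F))\|\le\varepsilon$.
- If $\lambda<1$, then $\pi(I)=0$, so $\|m(\pi F)\|\le\varepsilon$. Now (6.2) with $s=0$ gives $\|m(T_{\lambda t}(\pi F))\|\le\varepsilon$.

Thus $\limsup_j\|m(F_j)\|\le\varepsilon$, and some $F_j$ satisfies $\|m(F_j)\|\le\varepsilon+s/2$. Repeat the construction with $s/2$, $s/4$, and so on. The corrections are summable. The limit is a symmetry congruent to $F$ modulo $I\otimes M_2$, with $\|m\|\le\varepsilon$.

**Conclusion.** It suffices to solve unital lifting problems [Bl], and we may take $B$ separable. Consider a unital map $S_\varepsilon\to B/\overline{\bigcup J_k}$. For large $k$, its symmetry lifts by functional calculus to a symmetry over $B/J_k$ with $\|m\|\le\varepsilon+s_0$. The preceding step corrects this lift so that $\|m\|\le\varepsilon$. This gives the required map $S_\varepsilon\to B/J_k$. ∎

By Theorems A and D, $C(S^2)$ is an inductive limit of semiprojective C\*-algebras, and in every such presentation all but finitely many of them are non-exact.
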